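\documentclass{amsart}
\usepackage{amssymb}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\A{{\mathbf A}}
\def\P{{\mathbf P}}
\def\HH{{\mathbf H}}
\def\Qb{\overline{\mathbf Q}}
\def\cA{{\mathcal A}}
\def\cX{{\mathcal X}}
\def\cU{{\mathcal U}}
\def\cG{{\mathcal G}}
\def\cY{{\mathcal Y}}
\def\cF{{\mathcal F}}
\def\fg{{\mathfrak g}}
\def\fm{{\mathfrak m}}
\def\fp{{\mathfrak p}}
\def\eps{\varepsilon}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Aut{\mathrm{Aut}}
\def\Lie{\mathrm{Lie}}
\def\Gr{\mathrm{Gr}}
\def\GL{\mathrm{GL}}
\def\Sp{\mathrm{Sp}}
\def\GSp{\mathrm{GSp}}
\def\hgt{\mathrm{ht}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exs}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}

\title[Abelian varieties without curves of small genus]{Abelian varieties over number fields without curves of small genus}
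\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We show in this paper that if the curves of an algebraic family over $\Qb$ do not map to a very general complex abelian variety of dimension $d$, then they do not map to most abelian varieties of dimension $d$ over number fields either.

Let us call $A$ a {\sl factor} of an abelian variety $X$ if $X$ is isogenous to a product $A\times B$. A curve $C$ has a non-constant map to a simple abelian variety $A$ exactly when $A$ is a factor of the jacobian $J(C)$. Take any family of abelian varieties $X$ of dimension $g$. Their factors of dimension $d$ fill a countable union of subvarieties of the moduli space. Even when all these subvarieties are proper, their union could a priori contain every algebraic point. We prove that it contains few, whatever $d$ and $g$ are.

It follows that for every $d\ge 4$ some abelian variety of dimension $d$ over $\Qb$ has no curve of geometric genus $\le d(d-1)/2$. It also follows that for every $d\ge3$ and every $g_0$ some jacobian of dimension $d$ over $\Q$ is not a factor of any hyperelliptic jacobian of dimension $\le g_0$.

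Several earlier theorems produce abelian varieties over number fields that behave like very general ones. Zarhin proved that the jacobian of $y^2=f(x)$ has endomorphism ring $\Z$ if $\deg f\ge5$ and the Galois group of $f$ is symmetric or alternating \cite{Z1}. He later proved that its Mumford--Tate group is as large as possible \cite{Z2}. The case $g=d$ of our problem includes the question of Katz and Oort on abelian varieties isogenous to no jacobian. Chai and Oort \cite{CO} answered it conditionally and Tsimerman \cite{T1} unconditionally. Masser and Zannier \cite{MZ} showed that most abelian varieties, counted by height, are examples. Tsimerman \cite{T2} went on to factors of jacobians of dimension $g<2d$. We know of no published result for $g\ge 2d$. The statements over $\C$ that we carry over to number fields are due to Pirola \cite{P1}, \cite{P2} and to Naranjo and Pirola \cite{NP}.

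The difficulty lies in the complement $B$, whose height and field of definition are unknown. Our main step bounds the height of $X$ by that of $A$, up to the logarithm of a degree, whenever $X$ cannot move in its family with $A$ held fixed. We deduce this from Griffiths' formula for the curvature of the Hodge bundle. The pattern, in which a semipositive line bundle is big unless a degeneracy occurs, comes from Habegger \cite{Ha} and from Dimitrov, Gao and Habegger \cite{DGH}. The rest follows the strategy of Pila and Zannier, as developed in \cite{HP} and \cite{MZ}. In the last step we perturb a proper intersection, as in density theorems for non-simple jacobians \cite{CP}.

The genus is bounded in all our statements, and our constants are not effective. We do not decide whether a single abelian variety over $\Qb$ can avoid the hyperelliptic curves of all genera.

\section{Main result}
\label{mainr}

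We view $\Qb$ as a subfield of $\C$. The abelian varieties and schemes called $A$, $X$, $\cA$, $\cX$ are principally polarized. Homomorphisms and factors are taken over $\C$. A {\sl very general} point is a complex point outside a suitable countable union of proper closed subvarieties.

We call $A$ {\sl Hodge generic} if its Mumford--Tate group is $\GSp_{2d}$, where $d=\dim A$. This implies $\End(A)=\Z$. If $A$ is defined over $\Qb$, we put $h(A)=\max(1,h_F(A))$, where $h_F$ is the stable Faltings height.

A homomorphism $\varphi:A\to X$ has {\sl level} $n\ge1$ if it pulls the polarization of $X$ back to $n$ times that of $A$. Such a $\varphi$ has finite kernel, so $A$ is a factor of $X$. If $\End(A)=\Z$ then every non-zero homomorphism $A\to X$ has a level.

\begin{thm}
\label{main}
Let $\cX\to S$ be an abelian scheme of relative dimension $g$ over a $\Qb$-variety, and let $d\ge1$. Assume that
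\begin{itemize}
\item[$(*)$] some complex abelian variety of dimension $d$ is a factor of no fibre $X_s$, $s\in S(\C)$.
\end{itemize}
Then there are constants $c,\kappa$ with the following property. Let $A$ be a Hodge generic abelian variety of dimension $d$ over a number field $k$. If $A$ is a factor of some fibre, then there are $s\in S(\Qb)$ and a homomorphism $A\to X_s$ of level at most
$$c\,\big([k:\Q]\,h(A)\big)^{\kappa}.$$
\end{thm}

The bound involves neither the height nor the degree of $s$. This is what allows us to specialize.

\begin{thm}
\label{transfer}
Let $\cX\to S$ be an abelian scheme over a $\Qb$-variety. Let $T$ be a smooth geometrically irreducible variety over a number field, with a dominant generically finite morphism $\varpi:T\to\A^r$. Let $\cA\to T$ be an abelian scheme of relative dimension $d$ whose monodromy is Zariski dense in $\Sp_{2d}$. Assume that a very general fibre of $\cA$ is a factor of no fibre of $\cX$.

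Then for all but $O(H^{r-1/2}\log H)$ of the points $a\in\Z^r\cap[-H,H]^r$, and for every $t\in T(\Qb)$ above $a$, the variety $A_t$ is Hodge generic and is a factor of no fibre of $\cX$.
\end{thm}

Let $\gamma_d$ be the least geometric genus of a curve on a very general principally polarized abelian variety of dimension $d$. Pirola \cite{P2} proved that $\gamma_d>d(d-1)/2$ for $d\ge4$.

\begin{cor}
\label{curves}
{\rm (i)} For every $d$ there is a Hodge generic abelian variety of dimension $d$ over $\Qb$ that contains no curve of geometric genus less than $\gamma_d$.

{\rm (ii)} For every $d\ge3$ and every $g_0$ there is a curve of genus $d$ over $\Q$ whose jacobian is Hodge generic and receives no non-constant map from any complex hyperelliptic curve of genus $\le g_0$.
\end{cor}

The proof also yields a finiteness theorem that holds for every Hodge generic variety.

\begin{thm}
\label{finite}
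Let $A$ be a Hodge generic abelian variety of dimension $d\ge3$ over a number field $k$, and let $g_0\ge2$. There are finitely many hyperelliptic curves $C_1,\dots,C_e$, each with a non-constant map to $A$, such that every complex hyperelliptic curve of genus $\le g_0$ with a non-constant map to $A$ covers some $C_i$. One may take $e\le c\,([k:\Q]h(A))^\kappa$, with $c,\kappa$ depending only on $d$ and $g_0$.
\end{thm}

\begin{exs}
\begin{enumerate}
\item
Fix $g_0$. Among the ternary quartic forms with integer coefficients bounded by $H$, all but $O(H^{29/2}\log H)$ define a smooth curve whose jacobian receives no non-constant map from a hyperelliptic curve of genus $\le g_0$. This follows from Theorem \ref{transfer}, since a very general abelian variety of dimension $\ge 3$ receives no non-constant map from a hyperelliptic curve \cite{P1}.
\item
By \cite{Z2}, Theorem \ref{finite} applies to the jacobian of $y^2=f(x)$ whenever $f\in k[x]$ has degree $N\ge7$ and symmetric or alternating Galois group. One such polynomial over $\Q$ is $x^N-x-1$ (\cite{Se1}, p.~42).
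\end{enumerate}
\end{exs}

\begin{rem}
\label{reduce}
Theorems \ref{main} and \ref{transfer} depend only on the set of isomorphism classes of the fibres $X_s$. The corresponding subset of the moduli space $\cA_{g,3}$ with full level $3$ structure is constructible. It is therefore a finite union of locally closed affine subvarieties, and we may treat these one at a time.

So from now on {\sl $S$ is a locally closed subvariety of $\cA_{g,3}$ with a closed embedding into $\A^m$, all defined over a number field $K$, and $\cX$ is the universal family}. We write $x_1,\dots,x_m$ for the coordinates on $\A^m$.
\end{rem}

For a complex abelian variety $A$ of dimension $d$ put
$$L_n(A)=\{s\in S(\C)\mid \text{there is a homomorphism $A\to X_s$ of level $n$}\}.$$
For a family $\cA\to T$ put $L_n(\cA)=\{(t,s)\mid s\in L_n(A_t)\}$. The homomorphisms of level $n$ between two abelian schemes are parametrized by a finite scheme over the base. Hence these sets are Zariski closed.

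The letters $c,\kappa$ denote positive constants that may change from line to line. They may depend on $d$ and on the families under consideration, and $c$ may depend on $\eps$ when an $\eps$ is present. They never depend on $A$, $n$, $s$ or $\Lambda$.

The theorems above rest on three further statements. The first bounds degrees.

\begin{thm}
\label{degree}
For every $A$, every $n$ and every affine subspace $\Lambda\subset\C^m$, the sum of the degrees of the irreducible components of $L_n(A)\cap\Lambda$ is at most $cn^{c}$. If $T$ is closed in an affine space, a bound of the same form holds for $L_n(\cA)$.
\end{thm}

The second bounds heights. We write $h(\cdot)$ also for the logarithmic Weil height on affine space.

\begin{thm}
\label{height}
Let $\xi:S\to\A^j$, $j\ge0$, be a morphism over $\Qb$. There is a constant $c$ such that
$$h(X_s)\le c\,\big(h(A)+\log n+h(\xi(s))\big)$$
whenever $A$ is defined over $\Qb$ and $s\in S(\Qb)$ is an isolated point of $L_n(A)\cap\xi^{-1}(\xi(s))$.
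\end{thm}

The third is the only one that uses $(*)$.

\begin{thm}
\label{count}
Assume $(*)$ and let $\eps>0$. For every Hodge generic $A$, every $n$ and every affine subspace $\Lambda\subset\C^m$, the set $L_n(A)\cap\Lambda$ has at most $cn^{\eps}$ isolated points.
\end{thm}

Section \ref{heights} contains the proof of Theorem \ref{height}. Theorems \ref{degree} and \ref{count} occupy Sections \ref{counting} and \ref{monodromy}. We first draw the consequences.

\section{Proof of main result}

We use the isogeny theorem of Masser and W\"ustholz \cite{MW}, in the form given by Gaudron and R\'emond (\cite{GR}, Th.~1.4). If an abelian variety is isogenous to $X$ over a number field $k$, then it has an isogeny to $X$ of degree at most $c([k:\Q]h(X))^\kappa$. Here $c,\kappa$ depend only on $\dim X$, and no compatibility with polarizations is assumed.

\begin{lem}
\label{isog}
Let $A$ and $X$ be defined over a number field $k$, with $\dim X=g$ and $\End(A)=\Z$. If $A$ is a factor of $X$, then there is a homomorphism $A\to X$ of level at most $c([k:\Q]h(X))^\kappa$.
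\end{lem}

\begin{proof}
All homomorphisms $A\to X$ are defined over the field of $3$-torsion points of $A\times X$ \cite{Si}, which has bounded degree over $k$. Over that field $X$ is isogenous to $A^e\times B$, with $e\ge1$ and $\Hom(A,B)=0$. Choose an isogeny $u:A^e\times B\to X$ of degree $\delta\le c([k:\Q]h(X))^\kappa$.

The pull-back of the polarization of $X$ has degree $\delta^2$. It is a product polarization, because $\Hom(A,B)=0$. Its restriction to $A^e$ is given by a positive definite symmetric integer matrix $Q$ and has degree $(\det Q)^{2d}$. Thus $\det Q\le\delta$. By Minkowski's theorem there is a non-zero $v\in\Z^e$ with ${}^tvQv\le c\delta$. The composition of $v:A\to A^e$ with $u$ has level ${}^tvQv$.
\end{proof}

Let $c_1$ be the constant for $L_n(A)\cap\Lambda$ in Theorem \ref{degree}. An {\sl $n$-slice} is an affine subspace given by equations $x_i=a_i$ $(i\in I)$, where $I\subset\{1,\dots,m\}$ and the $a_i$ are integers between $0$ and $c_1n^{c_1}$. We allow $I$ to be empty.

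\begin{lem}
\label{core}
Assume $(*)$. Let $A$ be Hodge generic and defined over a number field $k$. Let $\Lambda$ be an $n$-slice and $s$ an isolated point of $L_n(A)\cap\Lambda$. If $n$ is the least level of a homomorphism $A\to X_s$, then $n\le c([k:\Q]h(A))^\kappa$.
\end{lem}

\begin{proof}
The group $\Aut(\C/kK)$ permutes the isolated points of $L_n(A)\cap\Lambda$. By Theorem \ref{count}, $s$ is algebraic of degree at most $cn^\eps$ over $kK$.

Apply Theorem \ref{height} with $\xi=(x_i)_{i\in I}$. There are only finitely many such maps, so the constant is uniform, and
$$h(X_s)\le c\,(h(A)+\log n)\le c\,h(A)\,n^\eps .$$
Lemma \ref{isog} now gives $n\le c\,([k:\Q]\,h(A)\,n^{2\eps})^\kappa$, with $\kappa$ independent of $\eps$. Take $\eps=1/(4\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n$ be least such that $L_n(A)\ne\emptyset$. By Lemma \ref{core}, it is enough to find an $n$-slice $\Lambda$ for which $L_n(A)\cap\Lambda$ is finite and non-empty.

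Start with $\Lambda=\C^m$. Suppose that $L_n(A)\cap\Lambda$ is infinite. Cutting one of its components by general hyperplanes, we obtain an irreducible curve in $L_n(A)\cap\Lambda$ of degree $\delta\le c_1n^{c_1}$. Some coordinate $x_i$ is non-constant on this curve. The curve has at most $\delta$ places at infinity, so $x_i$ omits at most $\delta$ values on it. Hence $x_i$ takes an integer value $a_i\in[0,\delta]$. Add the equation $x_i=a_i$ to those of $\Lambda$. The intersection with $L_n(A)$ remains non-empty. The process stops after at most $m$ steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
The assumption implies $(*)$. We may shrink $T$ so that it is affine and finite \'etale over an open subset of $\A^r$. This discards $O(H^{r-1})$ points $a$. Embed $T$ as a closed subvariety of an affine space in such a way that $\varpi$ is a coordinate projection.

Fix a prime $\ell$ and let $\Pi\subset\GSp_{2d}(\Z_\ell)$ be the image of the arithmetic fundamental group of $T$. It contains an open subgroup of $\Sp_{2d}(\Z_\ell)$. The Frattini subgroup of $\Pi$ is open (\cite{Se2}, \S10.6), and so defines a finite irreducible cover of $T$. By the quantitative Hilbert irreducibility theorem (\cite{Se1}, \S\S3.2--3.4), the fibre of this cover above $a$ is irreducible for all but $O(H^{r-1/2}\log H)$ of our points $a$. For such $a$ and for $t$ above $a$, the $\ell$-adic Galois image of $A_t$ is all of $\Pi$. An open subgroup of this image lies in the Mumford--Tate group \cite{D1}, so $A_t$ is Hodge generic.

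Suppose that such an $A_t$ is a factor of a fibre of $\cX$. The point $t$ has bounded degree, and $h(A_t)\le c\log H$. By Theorem \ref{main}, $a$ lies in the projection of $L_n(\cA)$ to $\A^r$ for some $n\le c(\log H)^\kappa$. None of these projections is dense, since otherwise all fibres of $\cA$ over a dense open set would be factors. Linear projections do not increase degrees. So by Theorem \ref{degree} all such $a$ lie on one hypersurface of degree at most $c(\log H)^\kappa$, with new constants. This hypersurface contains $O(H^{r-1}(\log H)^\kappa)$ integer points of the box.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
For (i), let $T$ be an affine open subset of $\cA_{d,3}$, with a finite map onto an affine space. Apply Theorem \ref{transfer} to the jacobians of genus $g$, for each $g<\gamma_d$.

For (ii), recall that a general trigonal curve of genus $d$ belongs to a fixed linear system on $\P^1\times\P^1$ or on the blow-up of $\P^2$ at a point. The equations of the smooth members form an open subset $T$ of an affine space over $\Q$. The image of $T$ in the moduli space of abelian varieties has dimension $\min(2d+1,3d-3)\ge 2d$. Its closure contains the hyperelliptic jacobians, some of which are Hodge generic. So the generic Mumford--Tate group is $\GSp_{2d}$. The connected monodromy group is normal in $\Sp_{2d}$ \cite{An} and non-trivial, hence equal to $\Sp_{2d}$.

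Naranjo and Pirola \cite{NP} proved that a very general member of a family with at least $2d$ moduli is not dominated by a hyperelliptic jacobian. So Theorem \ref{transfer} applies to the hyperelliptic jacobians of each genus $g\le g_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Consider a hyperelliptic curve with a non-constant map to $A$. Call it {\sl minimal} if it covers no curve of smaller genus that has such a map. A curve of genus $\ge2$ covered by a hyperelliptic curve is hyperelliptic. So it suffices to bound the number of minimal curves of each genus $g\le g_0$. Let $S$ be one of the pieces, as in Remark \ref{reduce}, of the locus of hyperelliptic jacobians of dimension $g$. Condition $(*)$ holds by \cite{P1}.

Let $s\in S(\C)$ correspond to a minimal curve $C$, and let $n$ be the least level of a homomorphism $A\to J(C)$. We claim that $s$ is isolated in $L_n(A)$. The argument is Pirola's \cite{P1}. If the claim fails, there is a non-isotrivial family of hyperelliptic curves $\mathcal C\to B$ over a smooth connected curve, with $C$ as a fibre, together with a family of non-zero homomorphisms $A\to J(C_b)$. After a finite base change the family has a Weierstrass section. The Abel--Jacobi map and the dual homomorphisms then give a morphism $u:\mathcal C\to A$. It is non-constant on every fibre and satisfies $u\circ\iota=-u$, where $\iota$ is the hyperelliptic involution.

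The pull-back under $u$ of a holomorphic $2$-form on $A$ is $\iota$-invariant. It descends to the $\P^1$-bundle $\mathcal C/\iota$ and therefore vanishes. Hence $u(\mathcal C)$ is a curve, and every $C_b$ covers its normalization $\Gamma$. Since the family is not isotrivial, $\Gamma$ has genus less than $g$. This contradicts the minimality of $C$ and proves the claim.

Lemma \ref{core} with $\Lambda=\C^m$ gives $n\le c([k:\Q]h(A))^\kappa$. For each such $n$, Theorem \ref{degree} bounds the number of isolated points of $L_n(A)$. Torelli's theorem finishes the proof.
\end{proof}

\section{Heights of rigid fibres}
\label{heights}

Let $\Gr\to S$ be the bundle of $d$-dimensional subspaces of $\Lie(\cX)$, and $\cU$ the tautological subbundle. The Riemann form of the polarization is a hermitian metric on $\Lie(\cX)$, which we call the Hodge metric. For $y\in\Gr$ above $s$, we write $X_y=X_s$ and $\xi(y)=\xi(s)$.

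Let $y\in\Gr(\Qb)$. Choose a number field $k$ over which $y$ is rational and $X_y$ is semistable. Intersect $\cU_y$ with the Lie algebra of the N\'eron model of $X_y$, and give the resulting lattice the Hodge metric at each infinite place. Let $\eta(y)$ be {\sl minus} its Arakelov degree, divided by $[k:\Q]$.

Suppose that $\cU_y=d\varphi(\Lie(A))$ for some $\varphi:A\to X_y$ of level $n$. Enlarge $k$ so that $A$ is semistable and $\varphi$ is defined over $k$. The normalized degree of the Lie algebra of the N\'eron model of $A$ is $-h_F(A)$, up to an additive constant depending on $d$. The map $d\varphi$ respects the integral structures and multiplies lengths by $\sqrt n$. Therefore
\begin{equation}
\label{eta}
\eta(y)\le h_F(A)+\frac d2\log n+c .
\end{equation}

We next recall the curvature of $\cU$ \cite{Gr}. Write $H_1(X_s,\C)=F_s\oplus\overline{F}_s$, where $F_s$ is the kernel of the map to $\Lie(X_s)$. Let $U_y\subset\overline{F}_s$ be the subspace that maps isomorphically onto $\cU_y$. Take a holomorphic disc in $\Gr(\C)$ with coordinate $u$, and let $\nabla$ be the flat connection on homology. For a section $v$ of $U$ put
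$$a(v)=\nabla_{\partial/\partial u}v \bmod U\ \in\ \overline F/U,\qquad
b(v)=\nabla_{\partial/\partial\bar u}v\bmod U\ \in\ (U\oplus F)/U .$$
The curvature form of $(\det\cU)^{-1}$ on the disc is a positive multiple of
$$(\|a\|^2+\|b\|^2)\,i\,du\wedge d\bar u.$$
Here $b$ accounts for the curvature of $\Lie(\cX)$, and $a$ is the second fundamental form of $\cU$.

Let $\omega$ be the sum of the curvature form of $(\det\cU)^{-1}$ and the pull-back under $\xi$ of the Fubini--Study form. Then $\omega$ is a closed semipositive $(1,1)$-form. {\sl If $\omega$ vanishes on a holomorphic disc, then $U$ is flat and $\xi$ is constant on that disc.}

Call an irreducible closed $\Qb$-subvariety $Y\subset\Gr$ {\sl non-degenerate} if $\omega$ is positive definite on the tangent space at some smooth point of $Y(\C)$. A point counts as non-degenerate.

\begin{lem}
\label{big}
If $Y$ is non-degenerate, then there is a constant $c_Y$ such that
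$$h(X_y)\le c_Y\big(\eta(y)+h(\xi(y))+c_Y\big)$$
for all algebraic points $y$ of a dense open subset of $Y$.
\end{lem}

\begin{proof}
We may assume $\dim Y>0$, and we may replace $Y$ by a generically finite cover of an open subset. By Gabber's lemma \cite{D2} we may then assume that $Y$ is open in the generic fibre of a projective scheme $\cY$ over the integers of a number field, and that $\cX$ extends to a semiabelian scheme $\cG$ over $\cY$. Replacing $\cY$ by the closure of a graph, we extend $\cU$ to a subbundle of $\Lie(\cG)$ and $\xi$ to a morphism $\cY\to\P^j$.

Shrink $Y$ and choose a resolution $\overline Y$ of the generic fibre of $\cY$ such that $\overline Y\setminus Y$ is a divisor with normal crossings. Let $\sigma$ be the canonical section of the line bundle of this divisor, with a continuous metric for which $\|\sigma\|\le1$. Put $\lambda=2-\log\|\sigma\|$.

Fix a continuous hermitian metric on $\Lie(\cG)$ at each infinite place. Its ratio to the Hodge metric lies between $\lambda^{-c}$ and $\lambda^{c}$ (\cite{Mu}, Th.~3.1; \cite{FC}, Ch.~V--VI). Indeed, near a boundary $z_1\cdots z_q=0$ the period matrix has the form
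$$\Omega=\sum_\alpha N_\alpha\frac{\log z_\alpha}{2\pi i}+(\text{holomorphic}),$$
and the Hodge metric has matrix $(\mathrm{Im}\,\Omega)^{-1}$ in a local frame of $\Lie(\cG)$.

{\bf Step 1}. The line bundle $M=(\det\cU)^{-1}\otimes\xi^*\mathcal O(1)$ on $\overline Y$ is big. Let $\psi$ be a local weight of the metric on $M$ with curvature $\omega$. It is plurisubharmonic off the boundary, and $|\psi|\le c\log\lambda$. For every $\delta>0$ the function $\psi+\delta\log|z_1\cdots z_q|$ is bounded above, and so extends plurisubharmonically. By the maximum principle on a polydisc, it has an upper bound independent of $\delta$. Hence $\psi$ is bounded above and extends too.

So $c_1(M)$ contains a closed positive current that equals $\omega$ on $Y(\C)$. By Boucksom's theorem (\cite{Bo}, Th.~1.2), the volume of $M$ is at least $\int_{Y(\C)}\omega^{\dim Y}$. This integral is positive.

{\bf Step 2}. Let $\hgt\ge1$ be a Weil height on $\overline Y$ for an ample bundle. Define $\eta_0$ in the same way as $\eta$, using the continuous metrics in place of the Hodge metric. The pull-back of $\cG$ to the ring of integers of a field of definition of $y$ is the identity component of the N\'eron model of $X_y$. Hence $\eta_0(y)+h(\xi(y))$ is a Weil height for $M$. Since $M$ is big,
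$$\hgt(y)\le c\,\big(\eta_0(y)+h(\xi(y))\big)+O(1)$$
on a dense open subset.

The mean of $\lambda$ over the complex conjugates of $y$ is at most $c\,\hgt(y)$. Indeed, up to a constant it is the archimedean part of the height attached to the boundary, and the finite part of that height is bounded below. By concavity of the logarithm,
$$|\eta(y)-\eta_0(y)|\le c\log(2\,\hgt(y)).$$
The same comparison for $\det\Lie(\cG)$ gives $h(X_y)\le c\,\hgt(y)$. We absorb the logarithmic term into $\hgt(y)$, and the lemma follows.
\end{proof}

\begin{lem}
\label{flat}
Let $Y$ be degenerate, and let $y_0\in Y(\C)$ lie above $s_0$. Suppose that $\cU_{y_0}=d\varphi(\Lie(A))$ for some $\varphi:A\to X_{s_0}$ of level $n$. Then $s_0$ is not isolated in $L_n(A)\cap\xi^{-1}(\xi(s_0))$.
\end{lem}

\begin{proof}
The smooth points of $Y(\C)$ near which $\omega$ has constant rank are dense in the analytic topology. Near such a point $y$ the kernel of $\omega$ is a non-zero distribution of complex subspaces. It is integrable because $\omega$ is closed, and its leaves are complex submanifolds. So $y$ lies on a non-constant holomorphic disc in $Y$ along which $U$ is flat and $\xi$ is constant.

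Over a small neighbourhood $Y_0$ of $y_0$ in $Y(\C)$, identify the complex homology of all fibres with one vector space. Consider the quadruples $(y,U',U'',z)$ in which $y\in Y_0$, $U'$ and $U''$ are $d$-dimensional subspaces of this space, $z\in\C^j$, and
$$U'\ \text{maps into}\ \cU_y,\qquad U''\subset F_s,\qquad \xi(s)=z .$$
Here $s$ is the image of $y$ in $S$. These quadruples form a complex analytic space. Let $p$ be its holomorphic projection to the triples $(U',U'',z)$.

By the first paragraph, the fibre of $p$ has positive dimension at $(y,U_y,\overline{U}_y,\xi(y))$ for a dense set of $y$. This point depends continuously on $y$, and the local dimension of fibres is upper semicontinuous. So the fibre also has positive dimension at the point given by $y=y_0$.

On this last fibre, near $y_0$, the subspace $\cU_y$ is the image of $U_{y_0}$. Thus $y$ is determined by $s$. We obtain a germ of positive dimension in $S(\C)$ at $s_0$, on which $\xi$ is constant and $\overline{U}_{y_0}\subset F_s$. But $\overline{U}_{y_0}$ is the image under $\varphi_*$ of the kernel of $H_1(A,\C)\to\Lie(A)$. Hence the integral map $\varphi_*$ defines a homomorphism $A\to X_s$ of level $n$ at every point of the germ.
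\end{proof}

\begin{proof}[Proof of Theorem \ref{height}]
For each triple $(A,n,s)$ as in the theorem, choose $\varphi:A\to X_s$ of level $n$. Let $y\in\Gr(\Qb)$ be given by $d\varphi(\Lie(A))$. We show by noetherian induction that for each irreducible closed $Y\subset\Gr$ the desired inequality holds, with one constant, for all such $y$ in $Y$.

If $Y$ is degenerate, it contains no such $y$, by Lemma \ref{flat}. If $Y$ is non-degenerate, Lemma \ref{big} and \eqref{eta} give the inequality outside a proper closed subset of $Y$. The induction hypothesis applies to the components of that subset.
\end{proof}

\section{Counting rigid fibres}
\label{counting}

For $\Omega$ in the Siegel space $\HH_g$ let $X_\Omega=\C^g/(\Z^g+\Omega\Z^g)$, with homology $\Z^{2g}$. Let $F_\Omega\subset\C^{2g}$ be the kernel of the map to $\Lie(X_\Omega)$. The map $\Omega\mapsto F_\Omega$ identifies $\HH_g$ with an open subset of the Lagrangian Grassmannian, and we let $\Sp_{2g}$ act through this identification. Define $A_\tau$ and $F_\tau$ for $\tau\in\HH_d$ in the same way. An integer $2g\times2d$ matrix $\beta$ is a homomorphism $A_\tau\to X_\Omega$ if and only if $\beta F_\tau\subset F_\Omega$. It has level $n$ if and only if it multiplies the symplectic form by $n$.

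The uniformization $\pi:\HH_g\to\cA_{g,3}(\C)$ is a local isomorphism. Let $\cF_g$ be Siegel's fundamental domain. Let $\cF$ be a finite union of $\Sp_{2g}(\Z)$-translates of $\cF_g$ that $\pi$ maps onto $\cA_{g,3}(\C)$. The word {\sl definable} refers to the o-minimal structure $\R_{\mathrm{an},\exp}$, which has analytic cell decomposition \cite{DM}. The restriction of $\pi$ to $\cF$ has finite fibres and is definable \cite{PS}.

\begin{lem}
\label{matrix}
If $\tau\in\cF_d$, $\Omega\in\cF$ and $\beta:A_\tau\to X_\Omega$ has level $n$, then the entries of $\beta$ are at most $cn^{2g}$ in absolute value.
\end{lem}

\begin{proof}
We may assume $\Omega\in\cF_g$. Call a basis $(e_i)$ of a euclidean space {\sl $b$-reduced} if its Gram--Schmidt coefficients are at most $b$ in absolute value and its orthogonalized vectors satisfy $|e_i^*|\le b|e_{i+1}^*|$. We use Orr's theorem for $\GL_{2g}$ (\cite{Or}, Th.~1.1): if two $b$-reduced bases are related by an integer matrix $\gamma$, then the entries of $\gamma$ are $O_{b,g}(|\det\gamma|)$.

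Give $\R^{2g}$ the metric defined by the Riemann form of $X_\Omega$. List the standard vectors of $\Z^g$ in reverse order, followed by the columns of $\Omega$. Since $\Omega\in\cF_g$, this basis is $b$-reduced for some $b=b(g)$. The same holds for $\tau$. As $\beta$ multiplies lengths by $\sqrt n$, it carries the latter basis to a $b$-reduced basis of $\beta\Z^{2d}$.

Let $\beta^\dagger:X_\Omega\to A_\tau$ be the dual homomorphism, so that $\beta^\dagger\beta=n$. Its kernel $E\subset\Z^{2g}$ is orthogonal to $\beta\Z^{2d}$. The lattice $\beta\Z^{2d}\oplus E$ contains $n\Z^{2g}$, so its index is at most $n^{2g}$. Choose a Minkowski reduced basis of $E$. Interleave it with the basis of $\beta\Z^{2d}$, keeping the order within each basis and sorting by the running maximum of the orthogonalized lengths. The result is $b'$-reduced for some $b'=b'(g)$. Its transition matrix contains the columns of $\beta$, up to order, and Orr's theorem applies.
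\end{proof}

For $\tau\in\HH_d$ and a {\sl real} matrix $\beta$ put
$$L(\tau,\beta)=\{\pi(\Omega)\mid\Omega\in\cF,\ \beta F_\tau\subset F_\Omega\}\cap S(\C).$$
The sets $L(\tau,\beta)\cap\Lambda$ form a definable family with parameters $\tau,\beta,\Lambda$. Let $\mathcal B_n$ be the set of integer matrices that multiply the symplectic form by $n$ and satisfy the bound of Lemma \ref{matrix}. For $\tau\in\cF_d$ we have
\begin{equation}
\label{union}
L_n(A_\tau)=\bigcup_{\beta\in\mathcal B_n}L(\tau,\beta).
\end{equation}

\begin{proof}[Proof of Theorem \ref{degree}]
The number of isolated points is uniformly bounded in a definable family. So by \eqref{union} the set $L_n(A)\cap\Lambda$ has at most $cn^c$ isolated points, for every $\Lambda$. Intersect $\Lambda$ with $i$ general hyperplanes. The resulting intersection has at least as many isolated points as the sum of the degrees of the $i$-dimensional components of $L_n(A)\cap\Lambda$. Summing over $i$ gives the first assertion.

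For the second, repeat the argument with $L(\tau,\beta)$ replaced by the definable set of pairs $(t,s)$ such that $A_t\cong A_\tau$ and $s\in L(\tau,\beta)$ for some $\tau\in\cF_d$.
\end{proof}

We need the following form of the Pila--Wilkie theorem.

\begin{lem}
\label{blocks}
Let $(R_x)$ be a definable family of subsets of $\R^q$, and $(z_x)$ a definable family of maps from $R_x$ to a fixed euclidean space. Let $\eps>0$. For all $x$ and all $N\ge1$, the points of $R_x\cap\Z^q\cap[-N,N]^q$ lie in at most $cN^\eps$ sets $P\subset R_x$ with the following properties: $P$ is a connected real analytic submanifold (possibly a point), $P$ is locally semialgebraic, and $z_x$ is analytic on $P$.
\end{lem}

\begin{proof}
We use induction on $\max_x\dim R_x$. By Pila's theorem (\cite{Pi}, Th.~3.6), the points in question lie in at most $cN^{\eps/2}$ blocks contained in $R_x$, taken from finitely many definable families. A block is a connected definable manifold contained in a semialgebraic manifold of the same dimension.

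Decompose each of these families into analytic cells on which $z$ is analytic. This cuts each block into a bounded number of cells. Those of the same dimension as the block are open in it, so they have the required properties. The others belong to finitely many definable families of smaller fibre dimension. Apply the induction hypothesis to them, with $\eps/2$.
\end{proof}

We reduce Theorem \ref{count} to the following statement about complex analytic germs.

\begin{thm}
\label{germ}
Let $A_\tau$ be Hodge generic and let $S_1\subset S_\C$ be a closed subvariety. Let $u\mapsto(\beta(u),\Omega(u))$ be a holomorphic germ at $0\in\C$, with values in complex $2g\times2d$ matrices and in $\pi^{-1}(S_1)$. Put $\beta_0=\beta(0)$ and $\Omega_0=\Omega(0)$. Assume that:
\begin{enumerate}
\item $\beta(u)$ lies on an algebraic curve, and $\beta_0$ is rational and non-zero;
\item $\Omega(u)$ is non-constant and $\beta(u)F_\tau\subset F_{\Omega(u)}$;
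\item $\Omega_0$ is isolated in $\{\Omega\in\pi^{-1}(S_1)\mid\beta_0F_\tau\subset F_\Omega\}$.
\end{enumerate}
Then every complex abelian variety of dimension $d$ is a factor of $X_s$ for some $s\in S_1(\C)$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{count}]
Consider the definable set of tuples $(\tau,\Lambda,\beta,s,\Omega)$ such that
$$\Omega\in\cF,\quad \pi(\Omega)=s,\quad \beta F_\tau\subset F_\Omega,\quad s\ \text{is an isolated point of}\ L(\tau,\beta)\cap\Lambda .$$
Its fibres over $(\tau,\Lambda,\beta)$ are finite. It is therefore the union of the graphs of finitely many definable maps $(\tau,\Lambda,\beta)\mapsto(s,\Omega)$. Apply Lemma \ref{blocks} to each of them, with parameter $x=(\tau,\Lambda)$, exponent $\eps/2g$ and $N=cn^{2g}$. This gives at most $cn^\eps$ sets $P$ in all.

Write $A=A_\tau$ with $\tau\in\cF_d$. By \eqref{union}, each isolated point of $L_n(A)\cap\Lambda$ is the value of $s$ at some $\beta\in\mathcal B_n$ lying in one of the sets $P$. Suppose there are more isolated points than sets $P$. Then one $P$ contains two matrices of $\mathcal B_n$ that give distinct isolated points. Let $\beta_0$ be one of them, and $s_0$ the corresponding point.

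The analytic function $s$ is non-constant on the connected manifold $P$, so it is non-constant near $\beta_0$. Take an analytic semialgebraic chart of $P$ at $\beta_0$, and in it a line through $\beta_0$ on which $s$ is non-constant. We obtain a real analytic arc $(\beta(u),s(u),\Omega(u))$ with $\beta(0)=\beta_0$, whose first component lies on an algebraic curve. Extend it to small complex $u$. The relations
$$\pi(\Omega(u))=s(u)\in S\cap\Lambda,\qquad\beta(u)F_\tau\subset F_{\Omega(u)}$$
are complex analytic, so they persist.

Thus conditions (1) and (2) of Theorem \ref{germ} hold with $S_1=S\cap\Lambda$. Condition (3) holds because $s_0$ is isolated in $L_n(A)\cap\Lambda$. The conclusion of Theorem \ref{germ} contradicts $(*)$.
\end{proof}

\section{Monodromy}
\label{monodromy}

It remains to prove Theorem \ref{germ}, whose notation we keep. Put $s(u)=\pi(\Omega(u))$, and let $S'$ be the Zariski closure of this germ in $S_1$. It is irreducible and has positive dimension. Choose an analytic branch of $S'$ at $s(0)$ that contains the germ, and let $\widetilde S$ be its lift at $\Omega_0$.

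Put $V=H_1(X_{\Omega_0},\Q)=\Q^{2g}$. Let $G\subset\Sp(V)$ be the identity component of the Zariski closure of the monodromy group of the normalization of $S'$. The base point is the one given by our branch. We use the following facts, due to Deligne, Andr\'e \cite{An} and Moonen (\cite{Mo}, \S\S3--4).
\begin{itemize}
\item The group $G$ is semisimple and normal in the generic Mumford--Tate group of $S'$. In particular, the Mumford--Tate group of $X_{\Omega_0}$ normalizes $G$.
\item The orbit $D=G(\R)^+\Omega_0$ is a complex submanifold of $\HH_g$ containing $\widetilde S$. It is open in the projective variety $\check D=G(\C)\Omega_0$.
\item The image $\pi(D)$ is the smallest weakly special subvariety containing $S'$.
\end{itemize}
We also use the Ax--Schanuel theorem of Mok, Pila and Tsimerman (\cite{MPT}, Th.~1.1), applied to $\pi(D)$. It says that the Zariski closure of the non-constant germ $(\Omega(u),s(u))$ has dimension at least $\dim D+1$.

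\begin{proof}[Proof of Theorem \ref{germ}]
Put
$$D_0=\{\Omega\in D\mid\beta_0F_\tau\subset F_\Omega\},$$
and let $e$ be the dimension of $D_0$ at $\Omega_0$. By (3), $\Omega_0$ is isolated in $\widetilde S\cap D_0$.

{\bf Step 1}. We have $\dim\widetilde S+e\ge\dim D$. Indeed, let $B$ be the algebraic curve in (1), and consider the algebraic set
$$\{(\beta,\Omega)\in B\times\check D\mid\beta F_\tau\subset F_\Omega\}.$$
Its fibre over $\beta_0$ has dimension $e$ at $\Omega_0$. So the set has dimension at most $e+1$ at $(\beta_0,\Omega_0)$. It contains the Zariski closure of the germ $(\beta(u),\Omega(u))$, which is irreducible and passes through that point. Hence the Zariski closure of $\Omega(u)$ has dimension at most $e+1$. The Ax--Schanuel theorem gives
$$(e+1)+\dim S'\ge\dim D+1.$$

{\bf Step 2}. We construct two commuting actions of $\mathfrak{sp}_{2d}$ on $V$. Let $\fg=\Lie(G)$, and let $\fm$ be the Lie algebra of the Mumford--Tate group of $X_{\Omega_0}$.

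The map $\beta_0:H_1(A_\tau,\Q)\to V$ is a non-zero morphism of Hodge structures with irreducible source. It is therefore injective, and $\fm$ preserves its image. Since $A_\tau$ is Hodge generic, $\fm$ acts on this image through all of $\mathfrak{gsp}_{2d}$. As $\fm$ is reductive, it has a simple ideal $\fp$ that maps isomorphically onto $\mathfrak{sp}_{2d}$. We identify the two, so that $x\beta_0=\beta_0x$ for $x\in\fp$.

Every derivation of $\fg$ is inner. So each $x\in\fp$ has a unique decomposition
$$x=\rho_1(x)+\rho_2(x)$$
in $\End(V)$, with $\rho_1(x)\in\fg$ and with $\rho_2(x)$ commuting with $\fg$. By uniqueness, $\rho_1$ and $\rho_2$ are $\fm$-equivariant homomorphisms of Lie algebras over $\Q$. Their images commute.

Let $V'$ be the subspace killed by $\rho_2(\fp)$, and put $V''=\rho_2(\fp)V$. Then $V=V'\oplus V''$, and both summands are stable under $\fm$ and $G$. So they are Hodge substructures at every point of $D$.

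{\bf Step 3}. The Hodge structure on $V''$ is constant along $D$. Let $\nu\in\fm_\C$ be the operator equal to $0$ on $F_{\Omega_0}$ and to $1$ on $\overline{F}_{\Omega_0}$. Write $\nu=\mu+\nu'$, with $\mu\in\fp_\C$ and with $\nu'\in\fm_\C$ commuting with $\fp$. The operator $\nu'$ is semisimple, and by equivariance it commutes with $\rho_1(\fp)$ and $\rho_2(\fp)$.

The eigenvalues of $\mu$ in the standard representation of $\fp_\C$ are $\pm1/2$. In any non-trivial irreducible representation they are symmetric about $0$, and the largest is at least $1/2$.

Under $\rho_1$, $\rho_2$ and $\nu'$, the space $V_\C$ is a direct sum of tensor products $W_1\otimes W_2$ of irreducible $\fp_\C$-modules, on each of which $\nu'$ is a scalar $t$. Let $m_i$ be the largest eigenvalue of $\mu$ on $W_i$. Then $t\pm(m_1+m_2)$ are eigenvalues of $\nu$, so they lie in $\{0,1\}$. If $W_2$ is non-trivial, it follows that $W_1$ is trivial and $t=1/2$. Therefore
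$$\nu=\rho_2(\mu)+\tfrac12\quad\text{on }V''_\C .$$
This operator commutes with $G$, which proves the claim.

{\bf Step 4}. Write $\beta_0=\beta'+\beta''$ according to $V=V'\oplus V''$. If $\beta'=0$, then $D_0=D$ by Step 3. This is impossible, because $\widetilde S\subset D$ has positive dimension and $\Omega_0$ is isolated in $\widetilde S\cap D_0$. So $\beta'$ is a non-zero morphism of rational Hodge structures, and hence is injective. By Step 2,
\begin{equation}
\label{equiv}
\beta'F_\tau\subset F_\Omega\quad(\Omega\in D_0),\qquad \rho_1(x)\beta'=\beta'x\quad(x\in\fp).
\end{equation}

Consider the analytic germ at $(\Omega_0,\Omega_0,0)$ given by
$$\mathcal Z=\{(\Omega_1,\Omega_2,x)\in\widetilde S\times D_0\times\fp_\C\mid\Omega_1=\exp(\rho_1(x))\,\Omega_2\}.$$
Both sides of the equation lie in the manifold $\check D$, so $\mathcal Z$ is cut out by $\dim D$ equations. By Step 1, $\dim\mathcal Z\ge\dim\fp$. The base point is isolated in the fibre of $\mathcal Z$ over $x=0$. Hence the projection $\mathcal Z\to\fp_\C$ is a finite map of germs, and by dimension its image contains a neighbourhood of $0$.

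Let $x$ be a small {\sl real} element of $\fp_\C$, and choose $(\Omega_1,\Omega_2,x)\in\mathcal Z$. By \eqref{equiv},
$$\beta'F_{\exp(x)\tau}=\exp(\rho_1(x))\,\beta'F_\tau\subset F_{\Omega_1}.$$
Since $\beta'$ is rational and injective, $A_{\exp(x)\tau}$ is a factor of $X_{\pi(\Omega_1)}$, and $\pi(\Omega_1)\in S_1(\C)$. The points $\exp(x)\tau$ fill a neighbourhood of $\tau$ in $\HH_d$.

Every complex abelian variety is isogenous to a principally polarized one, and every orbit of $\Sp_{2d}(\Q)$ is dense in $\HH_d$. So every complex abelian variety of dimension $d$ is isogenous to one of these $A_{\exp(x)\tau}$. The theorem follows.
\end{proof}

\end{document}
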